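\documentclass{amsart}
\usepackage{amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Harnack meets capacity]{Harnack meets capacity: the exact condition for double phase and generalized Orlicz energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the scale invariant Harnack inequality for minimizers of generalized Orlicz energies. This includes the double phase energy with an arbitrary locally integrable coefficient. The condition involves only capacities, and it also characterizes H\"older estimates up to spherical boundaries. In the plane it is a Muckenhoupt condition in which indicator functions are replaced by gradients of optimal cut-off functions. As a consequence, the Harnack inequality passes from minimizers to all quasi-minimizers. This is a nonlinear counterpart of the stability theorem of Barlow and Murugan.
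\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask which degenerate energies obey the De Giorgi--Nash--Moser theory. The guiding example is Zhikov's double phase energy \cite{Zhi95},
\begin{equation}\label{eq:energy}
\J(v,\Omega)=\int_\Omega\phi(x,|\nabla v|)\,dx,\qquad \phi(x,t)=\tfrac1pt^p+\tfrac1qa(x)t^q,
\end{equation}
with $1<p<q<\infty$ and $a\ge0$. Its minimizers are the weak solutions of
\[
\dv\big(|\nabla u|^{p-2}\nabla u+a(x)|\nabla u|^{q-2}\nabla u\big)=0.
\]

For H\"older continuous $a$ and $q$ close to $p$, H\"older continuity and the Harnack inequality are known from \cite{CM15,BCM15}; see \cite{HHT17} for more general $\phi$. Adamadze, Diening, Kopaliani and Ok \cite{ADKO26} removed the continuity of $a$. In the spirit of Fabes, Kenig and Serapioni \cite{FKS82}, they derived H\"older continuity from the Muckenhoupt condition
\begin{equation}\label{eq:A}
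[\phi]_{\mathcal A}=\sup_Q\frac{\|\one_Q\|_\phi\|\one_Q\|_{\phi^*}}{|Q|}<\infty.
\end{equation}
Tran and Nguyen \cite{TN26} added the Harnack inequality. For variable exponents, Adamadze, Balci and Diening \cite{ABD26} obtained local boundedness and higher integrability from \eqref{eq:A} and a decay condition. The stated aims of this program are minimal assumptions on the coefficient and a single theory for all generalized Orlicz models.

These results give sufficient conditions. We find one that is also necessary, for every generalized N-function $\phi$ with growth between two powers $1<p\le q<\infty$. Precise definitions are in Section~\ref{sec:spaces}. For a ball $U$, measurable sets $E,F\Subset U$ and $t>0$, define the \emph{capacity} and the \emph{conductance} by
\begin{align*}
\capa_t(E,U)&=\inf\{\J(g,U):0\le g\le t,\ g=t\text{ on }E,\ g=0\text{ on }\partial U\},\\
\con_t(E,F,U)&=\inf\{\J(f,U):0\le f\le t,\ f=0\text{ on }E,\ f=t\text{ on }F\}.
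\end{align*}
Since $\J$ is not homogeneous, estimates may depend on the size of the solution. We therefore fix $T\in(0,\infty]$ and call a real number $0<t\le T$ a \emph{height}.

\begin{definition}\label{def:C}
We write $\phi\in\mathcal C_T$ if there are $C_0\ge2$ and $\kappa\ge10$ such that, for all heights $t$,
\begin{equation}\label{C1}\tag{C1}
\capa_t(2B,U)\le C_0\capa_t(B,U)
\end{equation}
for all balls with $4B\subset U\Subset\Omega$, and
\begin{equation}\label{C2}\tag{C2}
\min\{\capa_t(E,\kappa B),\capa_t(F,\kappa B)\}\le C_0\con_t(E,F,\kappa B)
\end{equation}
for all balls with $\kappa B\Subset\Omega$ and all measurable $E,F\subset B$.
\end{definition}

\begin{theorem}[Characterization of regularity]\label{thm:main}
Let $n\ge2$, let $\Omega\subset\R^n$ be open, let $\phi$ satisfy \eqref{eq:growth} and \eqref{eq:loc}, and let $T\in(0,\infty]$. The following are equivalent.
\begin{enumerate}
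\item $\phi\in\mathcal C_T$.
\item There is $H\ge1$ such that every minimizer $u$ in a ball $2B\Subset\Omega$ with $0\le u\le T$ satisfies
\[
\sup_Bu\le H\inf_Bu.
\]
\item There are $C,\beta>0$ with the following property. Let $B\Subset\Omega$ be a ball and $S$ a closed ball of at least the same radius. If $u$ has finite energy in $B$, vanishes on $B\cap S$, is a minimizer in $B\setminus S$, and $\osc_Bu\le T$, then
\[
\osc_{\sigma B}u\le C\sigma^\beta\osc_Bu\qquad\text{for }0<\sigma\le1.
\]
\item For every $K\ge1$, statements \textup{(b)} and \textup{(c)} hold for $K$-quasi-minimizers.
\end{enumerate}
In each implication the constants depend only on $n,p,q,K$ and the constants of the assumed statement.
\end{theorem}

In (c) the ball $S$ may miss $B$, so the interior H\"older estimate is included. For $T=\infty$ no boundedness is assumed in (b); it is part of the conclusion.

In the plane it is enough to test with balls. Let $\phi^*$ be the conjugate function and put
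\[
\capa^*_\tau(B,2B)=\inf\Big\{\int_{2B}\phi^*(x,|\nabla\zeta|)\,dx:\zeta\in C_c^\infty(2B),\ \zeta=\tau\text{ on }B\Big\}.
\]

\begin{theorem}[Capacitary Muckenhoupt condition]\label{thm:plane}
For $n=2$, the statements of Theorem~\ref{thm:main} hold if and only if there is $C_1\ge1$ such that
\begin{equation}\label{eq:M}
\capa^*_\tau(B,2B)\le C_1\capa_t(B,2B),\qquad\text{where }\tau=\frac{\capa_t(B,2B)}t,
\end{equation}
for all heights $t$ and all balls with $2B\Subset\Omega$.
\end{theorem}

For a weight, $\phi(x,t)=\omega(x)t^p$, condition \eqref{eq:M} reads
\[
\sup_B\Big(\inf_g\|\nabla g\|_\phi\Big)\Big(\inf_\zeta\|\nabla\zeta\|_{\phi^*}\Big)<\infty,
\]
where $g$ and $\zeta$ are cut-off functions between $B$ and $2B$ and $\zeta$ is smooth. Standard cut-off functions bound this product by a multiple of $[\phi]_{\mathcal A}$. So in the plane the Muckenhoupt condition becomes necessary once the cut-off functions are optimized.

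The implication (b)$\Rightarrow$(d) is a stability theorem. If the Harnack inequality holds for one energy, then it holds for all comparable energies and for all equations with the same growth and coercivity, variational or not. For linear equations this question has a long history. Doubling and the Poincar\'e inequality characterize the \emph{parabolic} Harnack inequality \cite{Gri91,Sal92}, and they are the usual hypotheses for the weighted $p$-Laplacian \cite{HKM93}. They are not necessary for the elliptic Harnack inequality; see \cite{GS05} and Example~\ref{ex:nondoubling}. Stability of the latter was proved for symmetric linear operators by Barlow and Murugan \cite{BM18}, after work of Bass \cite{Bas13}; see also \cite{BCM20}. They construct an auxiliary measure satisfying Poincar\'e and cut-off Sobolev inequalities, and they rely on Green functions and heat kernels. We are not aware of an earlier nonlinear version, even for the weighted $p$-Laplacian. Section~\ref{sec:manifolds} gives one for manifolds as well.

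Our proof uses no auxiliary measure and no Sobolev inequality. Both halves of De Giorgi's method therefore need a new source of gain. In the first half, \eqref{C2} lets us cut off a subsolution inside any one of many thin shells, and we choose the cheapest shell (Lemma~\ref{lem:DG}). In the second half one usually averages over many levels. This is not available here, because capacities at very different heights are not comparable. We average over many distances from a single level set instead (Lemmas~\ref{lem:scales} and~\ref{lem:expansion}).

Several ingredients are borrowed. Capacitary inequalities and dyadic truncation are due to Maz'ya \cite{Maz11}, and growth lemmas in terms of capacity go back to Landis \cite{Lan98}. Good spheres are selected for non-uniformly elliptic equations in \cite{BS21}. The passage to the Harnack inequality follows the Krylov--Safonov scheme as used for De Giorgi classes \cite{DT84}, with a clustering lemma modeled on \cite{DGV06}.

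Section~\ref{sec:spaces} deals with capacities and contains the proof of Theorem~\ref{thm:plane} and the examples. Example~\ref{ex:A} recovers the H\"older continuity and Harnack inequality of \cite{ADKO26,TN26}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:regularity}.

\section{The model and its capacities}\label{sec:spaces}

This section collects everything that concerns the function spaces alone.

\subsection{The model}

Balls are open unless stated otherwise, and $\lambda B$ is the concentric dilate of $B$. Relations between functions hold almost everywhere, and $\sup$, $\inf$, $\osc$ are essential. We write $X\lesssim Y$ if $X\le cY$, where $c$ depends only on $n,p,q,K$ and the constants in the condition being assumed.

Let $\phi:\R^n\times[0,\infty)\to[0,\infty)$ be measurable in $x$ and convex in $t$, and let $\phi^*(x,s)=\sup_{t\ge0}(st-\phi(x,t))$. We assume that, for some $1<p\le q<\infty$,
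\begin{gather}
s^p\phi(x,t)\le\phi(x,st)\le s^q\phi(x,t)\qquad\text{for }s\ge1,\ t\ge0,\label{eq:growth}\\
\phi(\cdot,1),\ \phi^*(\cdot,1)\in L^1_{\rm loc}(\R^n).\label{eq:loc}
\end{gather}
This covers \eqref{eq:energy} for every $0\le a\in L^1_{\rm loc}$, every measurable variable exponent with values in $[p,q]$, and $\omega(x)t^p$ with $\omega,\omega^{1-p'}\in L^1_{\rm loc}$.

From \eqref{eq:growth} we get $\phi^*(x,\lambda s)\le\max\{\lambda^{p'},\lambda^{q'}\}\phi^*(x,s)$. Young's inequality then gives, for all $\lambda>0$,
\begin{equation}\label{eq:young}
\int_E|\nabla f|\,dx\le\frac{\J(f,E)}\lambda+\max\{\lambda^{p'-1},\lambda^{q'-1}\}\int_E\phi^*(x,1)\,dx.
\end{equation}

\subsection{Function spaces and quasi-minimizers}

For a bounded open set $D$, let $W(D)$ consist of all $f\in W^{1,1}(D)$ with $\J(f,D)<\infty$. Let $W_0(D)$ be the subspace of functions whose zero extension lies in $W^{1,1}(\R^n)$. We do not assume that smooth functions are dense.

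Truncation does not increase the energy, and the energy of a maximum is at most the sum of the energies. If $U$ is a ball, $f\in W(U)$, $g\in W_0(U)$ and $|f|\le|g|$, then $f\in W_0(U)$.

\begin{lemma}\label{lem:compact}
Every sequence $\psi_k\in W_0(D)$ with bounded energy has a subsequence that converges a.e.\ to some $\psi\in W_0(D)$ and satisfies $\J(f+\psi,D)\le\liminf\J(f+\psi_k,D)$ for all $f\in W(D)$.
\end{lemma}

\begin{proof}
By \eqref{eq:young} the gradients are bounded in $L^1$ and equi-integrable. So a subsequence converges weakly in $W^{1,1}(\R^n)$ and a.e. The energy is convex and lower semicontinuous on $W^{1,1}(D)$, hence weakly lower semicontinuous.
\end{proof}

We call $u\in W(D)$ a \emph{$K$-quasi-minimizer} in $D$ if
\[
\J(u,\{\psi\ne0\})\le K\J(u+\psi,\{\psi\ne0\})\qquad\text{for all }\psi\in W_0(D),
\]
and a \emph{minimizer} if $K=1$. By Lemma~\ref{lem:compact}, every class $f+W_0(D)$ contains a minimizer.

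Weak solutions of $\dv\mathbf A(x,u,\nabla u)=0$, with test functions in $W_0(D)$, are quasi-minimizers if
\[
\mathbf A\cdot\xi\ge\nu\phi(x,|\xi|),\qquad|\mathbf A|\le L\phi(x,|\xi|)/|\xi|.
\]
To see this, test with $\psi$ and use $\phi(x,s)t/s\le\epsilon\phi(x,s)+\epsilon^{1-q}\phi(x,t)$ for small $\epsilon$.

\subsection{The capacity condition}

In the definitions of $\capa_t$ and $\con_t$ we take $g\in W_0(U)$ and $f\in W(U)$, with $\inf\emptyset=\infty$. Such competitors are called \emph{admissible}.

\begin{lemma}\label{lem:cap}
The capacity $\capa_t(E,U)$ is finite, increasing and finitely subadditive in $E$, and decreasing in $U$. It is continuous along increasing sequences of sets, and it vanishes only if $|E|=0$. For $s\le t$,
\begin{equation}\label{eq:scale}
(t/s)^p\capa_s(E,U)\le\capa_t(E,U)\le(t/s)^q\capa_s(E,U).
\end{equation}
The infimum is attained, and we call any extremal a \emph{potential} of $E$ in $U$. A potential of a ball $B$ is a minimizer in $U\setminus\overline B$.
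\end{lemma}

\begin{proof}
Lemma~\ref{lem:compact} gives potentials. Applied to the potentials of an increasing sequence of sets, it gives the continuity. If $g$ is admissible, then $t|E|\le c(U)\int|\nabla g|\,dx$. So zero capacity forces $|E|=0$, by \eqref{eq:young} with $\lambda\to0$. The other claims follow from \eqref{eq:growth}, \eqref{eq:loc}, and taking maxima and truncations.
\end{proof}

By \eqref{eq:scale}, the class $\mathcal C_T$ is the same for all finite $T$; only the constants change. For $\phi\in\mathcal C_T$ we put
\[
\Gamma_t(B)=\capa_t(B,\kappa B),\qquad N=\log_2C_0.
\]
Let $B$ have radius $r$, let $10B\subset U\Subset\Omega$, and let $B'$ be a ball of radius $\rho r\le r$ centered in $B$. Double $B'$ until its radius lies in $[2r,4r)$. Then \eqref{C1} gives, for every height $t$,
\begin{equation}\label{eq:lower}
\capa_t(B',U)\ge(\rho/4)^N\capa_t(B,U).
\end{equation}

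\subsection{The Muckenhoupt condition in the plane}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We show that \eqref{eq:M} is equivalent to $\phi\in\mathcal C_T$.

\textit{Step 1: an alternative.} Assume \eqref{eq:M}, and let $f\in W(2B)$. We claim that either
\begin{equation}\label{eq:alt}
\capa_t(B,2B)\lesssim\J(f,2B),
\end{equation}
or some smooth Jordan curve $\gamma\subset2B$ surrounds $B$ and the trace of $f$ satisfies $\osc_\gamma f\le t/2$.

Choose a competitor $\zeta$ for $\capa^*_\tau(B,2B)$ with $\int\phi^*(x,|\nabla\zeta|)\,dx\le2C_1t\tau$. For a.e.\ $\lambda\in(0,\tau)$, the set $\{\zeta=\lambda\}$ is a finite union of smooth Jordan curves, on each of which the oscillation of $f$ is at most the line integral of $|\nabla f|$. One of these curves surrounds $B$. By the coarea formula and Young's inequality, some such curve $\gamma$ satisfies
\[
\tau\osc_\gamma f\le\int_{2B}|\nabla f||\nabla\zeta|\,dx\le\epsilon^{-q}\J(f,2B)+2\epsilon C_1t\tau .
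\]
Take $\epsilon=1/(8C_1)$. Since $t\tau=\capa_t(B,2B)$, the claim follows.

\textit{Step 2: \eqref{eq:M} implies $\phi\in\mathcal C_T$.} Let $f$ be admissible for $\con_t(E,F,10B)$. If \eqref{eq:alt} holds, both capacities in \eqref{C2} are $\lesssim\J(f,10B)$. Otherwise $f\le3t/4$ on $\gamma$ or $f\ge t/4$ on $\gamma$. Accordingly, $(4f-3t)_+$ or $(t-4f)_+$, set to zero outside $\gamma$, is admissible for the capacity of $F$ or of $E$. This proves \eqref{C2} with $\kappa=10$.

Next let $B$ have radius $r$, let $\frac32B\subset U$, and let $g$ be a potential of $B$ in $U$. Apply Step~1 to $g$ and $B'=B(x,r/4)$ with $x\in\partial B$. In the second alternative, $\gamma$ meets $B$, so $g\ge t/2$ on $\gamma$. The function equal to $t/2$ inside $\gamma$ and to $\min\{g,t/2\}$ outside is then admissible for $\capa_{t/2}(B',U)$. In both alternatives, $\capa_t(B',U)\lesssim\capa_t(B,U)$. By subadditivity, $\capa_t(\frac98B,U)\lesssim\capa_t(B,U)$. Six iterations give \eqref{C1}.

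\textit{Step 3: fields with a period.} Now assume $\phi\in\mathcal C_T$ and put $R=2B\setminus\overline B$. Let $G\in L^1(R,\R^2)$ be curl free with period $t$, that is, its local primitives increase by $t$ along one turn. We claim that, for some $c_0\in(0,1]$ depending only on $p,q,C_0,\kappa$,
\begin{equation}\label{eq:period}
\int_R\phi(x,|G|)\,dx\ge c_0\capa_t(B,2B).
\end{equation}

Take balls $B_0,\dots,B_m=B_0$ of radius $r/(4\kappa)$, with centers equally spaced on $\partial(\frac32B)$ and with $m=m(\kappa)$ so large that $\frac12B_i\subset B_{i+1}$. Choose primitives $f_i$ of $G$ on $\kappa B_i$ such that consecutive ones agree on their common domain and $f_m=f_0+t$. Put
\[
s=\frac t{2m},\qquad\alpha=\min_i\capa_s(\tfrac12B_i,2B).
\]
By \eqref{C1} and chaining, all balls of radius $r/(8\kappa)$ centered in $\frac32\overline B$ have comparable capacities in $2B$. Boundedly many of them cover $B$, so $\alpha\gtrsim\capa_t(B,2B)$.

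Suppose that $C_0\int_R\phi(x,|G|)\,dx<\alpha/2$. Call $i$ \emph{$k$-low} if $\capa_s(\{f_i\le k\}\cap B_i,2B)\ge\alpha/2$. In that case \eqref{C2} gives
\begin{equation}\label{eq:high}
\capa_s(\{f_i\ge k+s\}\cap B_i,2B)<\alpha/2.
\end{equation}
Subadditivity on $\frac12B_i$ then shows that $i+1$ is $(k+s)$-low. After one turn we find that if $0$ is $k$-low, then it is $(k-t/2)$-low. By continuity of the capacity, $0$ is $k$-low for large $k$, and hence for all $k$. Letting $k\to-\infty$ in \eqref{eq:high} gives $\capa_s(B_0,2B)\le\alpha/2$, a contradiction. This proves \eqref{eq:period}.

\textit{Step 4: duality.} Fix a radial $\zeta_0\in C_c^\infty(2B)$ equal to one near $\overline B$. The functional $\int_R\phi^*(x,|\cdot|)\,dx$ is convex and continuous on $L^{\phi^*}(R,\R^2)$. The dual of this space is $L^\phi(R,\R^2)$ \cite[Section~2.7]{DHHR11}, and the conjugate functional is $\int_R\phi(x,|\cdot|)\,dx$. We minimize over the gradients of $c_0\tau\zeta_0+C_c^\infty(R)$. Fenchel duality \cite[Chapter~III]{ET76} gives
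\[
\capa^*_{c_0\tau}(B,2B)\le\sup_V\Big(c_0\tau\int_RV\cdot\nabla\zeta_0\,dx-\int_R\phi(x,|V|)\,dx\Big),
\]
where $V\in L^\phi(R,\R^2)$ is divergence free.

Rotating $V$ by a right angle in the appropriate direction gives a curl free field with period $P=|\int_RV\cdot\nabla\zeta_0\,dx|$. If $P\ge t$, then convexity and \eqref{eq:period} give $\int_R\phi(x,|V|)\,dx\ge c_0\tau P$, so the bracket is at most zero. If $P<t$, the bracket is at most $c_0\tau t$. Thus $\capa^*_\tau(B,2B)\le c_0^{1-p'}t\tau$, which is \eqref{eq:M}.
\end{proof}

\subsection{Examples}

Here $\Omega=\R^n$, and $M$ is the Hardy--Littlewood maximal operator. The last two examples use Theorem~\ref{thm:main}; none is needed for its proof.

\begin{example}\label{ex:M}
If $\int\phi(x,Mf)\,dx\lesssim\int\phi(x,|f|)\,dx$ for all $f$, then $\phi\in\mathcal C_\infty$. By Muckenhoupt's theorem this applies to $\omega(x)t^p$ with $\omega\in A_p$, and to \eqref{eq:energy} with $a\in A_q$.

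Indeed, let $\zeta$ be a standard cut-off function between $2B$ and $4B$, and let $f_B$ be the mean of $f$ over $B$. On $4B$ we have $|f-f_B|\lesssim rM(\one_{4B}|\nabla f|)$, so
\[
\J(\zeta(f-f_B),4B)\lesssim\J(f,4B).
\]
If $f$ is admissible for $\con_t(E,F,10B)$, then $|f-f_B|\ge t/2$ on $E$ or on $F$. This gives \eqref{C2}. If $f$ is admissible for $\capa_t(B,U)$, then $f-\zeta(f-f_B)$ is admissible for $\capa_t(2B,U)$. This gives \eqref{C1}.
\end{example}

\begin{example}\label{ex:A}
Let $\phi$ be the double phase function, with $[\phi]_{\mathcal A}<\infty$. Let $u$ be a non-constant $K$-quasi-minimizer in a ball $U$, normalized by $\J(u,U)\le1$ as in \cite{ADKO26}. Put
\[
h=M(\one_U|\nabla u|),\qquad\tilde a=a+h^{p-q}.
\]
We claim that $\tilde a\in A_q$, with a constant depending only on $n,p,q,[\phi]_{\mathcal A}$. Let $f\ge0$ be supported in a cube $Q$. By \eqref{eq:A}, H\"older's inequality and $\|h\|_p\lesssim1$,
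\[
\Big(\int_Qa\Big)^{1/q}\fint_Qf\lesssim\|\one_Q\|_\phi\fint_Qf\lesssim\|f\|_\phi\lesssim\|f\|_{L^q(a)}+\|f\|_p\lesssim\|f\|_{L^q(\tilde a)}.
\]
By \cite{CR80}, $h^{(q-p)/(q-1)}\in A_1$, so $h^{p-q}\in A_q$. Hence the same bound holds with $h^{p-q}$ in place of $a$ on the left. Adding the two bounds proves the claim.

Let $\tilde\phi$ be the double phase function with coefficient $\tilde a$. Then $\phi\le\tilde\phi$, and $\tilde\phi(x,|\nabla u|)\le2\phi(x,|\nabla u|)$ because $|\nabla u|\le h$. So $u$ is a $2K$-quasi-minimizer for $\tilde\phi\in\mathcal C_\infty$. By Theorem~\ref{thm:main} and Theorem~\ref{thm:bounded} below, $u$ is locally H\"older continuous, and it satisfies the Harnack inequality if it is non-negative.
\end{example}

\begin{example}\label{ex:nondoubling}
Consider \eqref{eq:energy} with $a(x)=|x|^{-n}\log^{-2}(e+1/|x|)$; compare \cite{GS05} for linear examples of this kind. The measure $\phi(x,t)\,dx$ is not doubling for any $t>0$. Also $[\phi]_{\mathcal A}=\infty$, since $a\notin L^{1+\epsilon}_{\rm loc}$ violates the reverse H\"older inequality of \cite{ADKO26}. Nevertheless $\phi\in\mathcal C_\infty$.

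To see this, let $u\ge0$ be a minimizer in $2B$. One of the spheres $\partial(\frac54B)$, $\partial(\frac74B)$ has distance at least $r/4$ from the origin. On balls of radius $r/8$ centered on it, $a$ is comparable to a constant. Example~\ref{ex:M} and Theorem~\ref{thm:main}(d) give the Harnack inequality on a neighborhood of this sphere. The maximum principle extends it to $B$. So (b) holds, and hence (a).
\end{example}

\subsection{Cut-off functions}

The next two lemmas replace the Sobolev--Poincar\'e inequality. We assume $\phi\in\mathcal C_T$.

\begin{lemma}\label{lem:majorant}
Let $\kappa B\Subset\Omega$ and $w\in W(\kappa B)$ with $0\le w\le T$. Suppose that, for some $s>0$,
\[
\capa_s(\{w=0\}\cap B,\kappa B)>C_0\J(w,\kappa B).
\]
Then there is $0\le g\in W_0(\kappa B)$ with $g\ge(w-s)_+$ on $B$ and $\J(g,\kappa B)\le4^qC_0\J(w,\kappa B)$.
\end{lemma}

\begin{proof}
For $i\ge0$ put $s_i=(2^i-1)s$, $h_i=2^is$ and $F_i=\{w\ge s_{i+1}\}\cap B$. Let $g_i$ be a potential for $\capa_{h_i}(F_i,\kappa B)$. If $|F_i|=0$, then $g_i=0$. Otherwise $h_i\le T$, and $\min\{(w-s_i)_+,h_i\}$ is admissible for the conductance between $\{w=0\}\cap B$ and $F_i$. Since $h_i\ge s$, the hypothesis shows that the minimum in \eqref{C2} is the capacity of $F_i$. Thus
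\[
\J(g_i,\kappa B)\le C_0\J(w,\kappa B\cap\{s_i<w<s_{i+1}\}).
\]
By Lemma~\ref{lem:compact}, $g=4\sup_ig_i$ lies in $W_0(\kappa B)$ and obeys the energy bound. On $B\cap\{s_{i+1}\le w<s_{i+2}\}$ we have $g\ge4h_i>w$. These sets cover $B\cap\{w\ge s\}$.
\end{proof}

For a ball $B$ of radius $r$ we put $\rho_k=\frac r2(5\kappa)^{-k}$.

\begin{lemma}\label{lem:scales}
Let $8\kappa B\Subset\Omega$, $u\in W(8\kappa B)$, $\ell\in\mathbb N$ and $t,L>0$. Let $Z\ne\emptyset$ be closed and $d=\dist(\cdot,Z)$. Suppose that
\[
\Gamma_t(B')\le L\J(u,\kappa B')
\]
for all balls $B'=B(x,4\rho_k)$ with $1\le k\le\ell$, $x\in4\kappa B$ and $d(x)=\rho_k$. Then there is $f\in W(4\kappa B)$ with $0\le f\le t$, $f=t$ on $Z$, $f=0$ on $\{d\ge r/2\}$, and
\[
\J(f,4\kappa B)\le c(n,\kappa)L\,\ell^{1-p}\J(u,8\kappa B).
\]
\end{lemma}

\begin{proof}
Fix $k$, and take a maximal $\rho_k$-separated subset $\{x_i\}$ of $4\kappa B\cap\{d=\rho_k\}$. Let $g$ be the maximum of potentials of the balls $B_i=B(x_i,4\rho_k)$ in $\kappa B_i$, with $g=0$ if there are none. The balls $\kappa B_i$ lie in $8\kappa B\cap\{d<\rho_{k-1}\}$ and have bounded overlap. So the energy of $g$ is at most $cL\J(u,8\kappa B)$.

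Put $f_k=t$ on $\{d\le\rho_k\}$ and $f_k=g$ elsewhere. Since $g=t$ near $4\kappa B\cap\{d=\rho_k\}$, we have $f_k\in W(4\kappa B)$. Moreover, $\nabla f_k$ vanishes outside $\{\rho_k<d<\rho_{k-1}\}$, and these sets are disjoint. For $f=\ell^{-1}\sum_{k=1}^\ell f_k$, \eqref{eq:growth} therefore gives
\[
\J(f,4\kappa B)\le\ell^{-p}\sum_{k=1}^\ell\J(f_k,4\kappa B)\le cL\,\ell^{1-p}\J(u,8\kappa B).\qedhere
\]
\end{proof}

\section{Regularity results}\label{sec:regularity}

In the first two subsections we assume $\phi\in\mathcal C_T$, fix $K\ge1$, and prove (a)$\Rightarrow$(d). The implications (d)$\Rightarrow$(b) and (d)$\Rightarrow$(c) are trivial. The third subsection proves (b)$\Rightarrow$(a) and (c)$\Rightarrow$(a).

For a ball $U\Subset\Omega$, let $\mathcal S(U)$ be the class of all $0\le v\in W(U)$ such that
\begin{equation}\label{eq:S}
\J(v,\{\psi>0\})\le K\J(v-\psi,\{\psi>0\})\qquad\text{for all }\psi\in W_0(U),\ 0\le\psi\le v.
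\end{equation}
If $u$ is a $K$-quasi-minimizer in $U$, then $(u-k)_+$ and $(k-u)_+$ lie in $\mathcal S(U)$ for all $k\in\R$. The class is preserved by restriction to smaller balls and by $v\mapsto(v-k)_+$ for $k\ge0$.

\subsection{Caccioppoli inequality and local boundedness}

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
If $v\in\mathcal S(U)$, $v\le t$ and $B\Subset U$, then
\[
\J(v,B)\le K\capa_t(\{v>0\}\cap B,U).
\]
\end{lemma}

\begin{proof}
Let $g$ be a potential for the capacity on the right, and put $\psi=(v+g-t)_+$. Then $0\le\psi\le\min\{v,g\}$, so \eqref{eq:S} applies. The set $\{\psi>0\}$ contains $\{v>0\}\cap B$, and on it $v-\psi=t-g$.
\end{proof}

\begin{lemma}[De Giorgi lemma]\label{lem:DG}
There is $\delta>0$, depending only on $n,q,K,C_0,\kappa$, with the following property. If $v\in\mathcal S(\kappa B)$, $v\le T$, $t$ is a height, and
\[
\capa_t(\{v>0\}\cap B,\kappa B)+\J(v,B)\le\delta\,\Gamma_t(B),
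\]
then $v\le t$ on $\frac12B$.
\end{lemma}

\begin{proof}
Let $r$ be the radius of $B$, and write $U=\kappa B$ and $\Gamma=\Gamma_t(B)$. For $j\ge0$ put $B_j=\frac12(1+2^{-j})B$, $k_j=(1-2^{-j})t$ and
\[
Y_j=\Gamma^{-1}\Big(\capa_t(\{v>k_j\}\cap B_j,U)+\J\big((v-k_j)_+,B_j\big)\Big).
\]
Fix $j$, and put $w=(v-k_j)_+$, $s=2^{-j-2}t$ and $\lambda=(t/s)^q$. Note that $k_{j+1}=k_j+2s$. Suppose that $\rho>0$ satisfies
\begin{equation}\label{eq:rho}
\rho\le2^{-j-3}/\kappa,\qquad(\rho/4)^N>(1+C_0\lambda)Y_j.
\end{equation}

\textit{Step 1: small balls.} Let $B'$ have radius $\rho r$, with $\kappa B'\subset B_j$. By \eqref{eq:scale}, subadditivity and \eqref{eq:lower},
\begin{align*}
\capa_s(\{w=0\}\cap B',\kappa B')&\ge\lambda^{-1}\big(\capa_t(B',U)-\capa_t(\{w>0\}\cap B_j,U)\big)\\
&\ge\lambda^{-1}\big((\rho/4)^N-Y_j\big)\Gamma>C_0Y_j\Gamma\ge C_0\J(w,\kappa B').
\end{align*}
So Lemma~\ref{lem:majorant} applies to $w$ on every such ball.

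\textit{Step 2: a cheap shell.} The annulus $B_j\setminus B_{j+1}$ has width $2^{-j-2}r$. It contains at least $2^{-j-4}/(\kappa\rho)$ disjoint concentric open shells of width $2\kappa\rho r$. One of them, $\Sigma$, satisfies $\J(w,\Sigma)\lesssim2^j\rho Y_j\Gamma$. Let $B^*$ be the ball bounded by the middle sphere of $\Sigma$.

Cover $\partial B^*$ by the balls $B_i'$ of radius $\rho r$ centered at a maximal $\rho r$-separated subset of $\partial B^*$. The balls $\kappa B_i'$ lie in $\Sigma$ and have bounded overlap. Let $g$ be the maximum of the functions that Lemma~\ref{lem:majorant} gives for these balls. Then $g$ vanishes outside $\Sigma$, we have $g\ge(w-s)_+$ near $\partial B^*$, and
\[
\J(g,U)\lesssim2^j\rho Y_j\Gamma.
\]

\textit{Step 3: comparison.} The function $\psi=\one_{B^*}((w-s)_+-g)_+$ lies in $W_0(U)$, and $0\le\psi\le(w-s)_+$. The sum $g+\psi$ equals $(w-s)_+$ on $\{\psi>0\}$ and $g$ elsewhere. So \eqref{eq:S} for $(w-s)_+$ gives
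\[
\J(g+\psi,U)\le K\J(g,U).
\]
On $B_{j+1}$ we have $g+\psi=(w-s)_+$. This bounds the energy term of $Y_{j+1}$. It also shows that $\min\{g+\psi,s\}$ is admissible for $\capa_s(\{v>k_{j+1}\}\cap B_{j+1},U)$. Hence $Y_{j+1}\Gamma\le(1+\lambda)K\J(g,U)$. We have shown that \eqref{eq:rho} implies
\begin{equation}\label{eq:rec}
Y_{j+1}\le c_12^{(q+1)j}\rho Y_j.
\end{equation}

\textit{Step 4: iteration.} Put $b=2^{(q+1)N+q}$ and $\gamma=\min\{1/(8\kappa),1/(c_1b)\}$. Choose $\delta$ so that $2C_04^q\delta<(\gamma/4)^N$. By assumption $Y_0\le\delta$. If $Y_j\le\delta b^{-j}$, then $\rho=\gamma2^{-(q+1)j}$ satisfies \eqref{eq:rho}, and \eqref{eq:rec} gives $Y_{j+1}\le\delta b^{-j-1}$. Thus $Y_j\to0$. So $\{v>t\}\cap\frac12B$ has zero capacity and is a null set.
\end{proof}

\begin{corollary}\label{cor:thick}
Let $t$ be a height, $0<\eta<1$, and $v\in\mathcal S(\kappa B)$ with $v\le t$. If $\sup_{\frac12B}v>\eta t$, then
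\[
\capa_t(\{v>0\}\cap B,\kappa B)\gtrsim\eta^q\,\Gamma_t(B).
\]
\end{corollary}

\begin{proof}
The smallness hypothesis of Lemma~\ref{lem:DG} must fail at height $\eta t$. With Lemma~\ref{lem:cacc} this gives $(1+K)\capa_t(\{v>0\}\cap B,\kappa B)>\delta\Gamma_{\eta t}(B)\ge\delta\eta^q\Gamma_t(B)$.
\end{proof}

\begin{theorem}[$L^\infty$-estimate]\label{thm:bounded}
Let $u$ be a $K$-quasi-minimizer in $\kappa B\Subset\Omega$ with $\osc_{\kappa B}u\le T$. Then $\mu=\osc_{\frac12B}u$ is finite, and $\Gamma_\mu(B)\lesssim\J(u,\kappa B)$ if $\mu>0$.
\end{theorem}

\begin{proof}
Let $0<3t<\mu$. Choose $k$ such that $v_1=(k-u)_+$ and $v_2=(u-k-t)_+$ both have supremum larger than $t$ on $\frac12B$. Then $v_1,v_2\le T$. By \eqref{C2}, one of them satisfies $\capa_t(\{v_i>0\}\cap B,\kappa B)\le C_0\J(u,\kappa B)$. Lemma~\ref{lem:DG} now gives
\[
\delta\Gamma_t(B)<(1+C_0)\J(u,\kappa B).
\]
Since $\Gamma_t(B)\to\infty$ as $t\to\infty$, the number $\mu$ is finite. Now take $t=\mu/4$.
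\end{proof}

\subsection{Harnack inequality and H\"older continuity}

Put $\Lambda=80\kappa$. If $t$ is a height and $v\in\mathcal S(\Lambda B)$ satisfies $v\le t$, then Lemma~\ref{lem:cacc} and \eqref{eq:lower} give
\begin{equation}\label{eq:en}
\J(v,8\kappa B)\le K\capa_t(8\kappa B,\Lambda B)\lesssim\capa_t(4B,\Lambda B)\le\Gamma_t(4B).
\end{equation}

The \emph{essential closure} of a set $E$ consists of the points all of whose neighborhoods meet $E$ in positive measure. It is closed and contains almost every point of $E$.

\begin{lemma}[Expansion of positivity]\label{lem:expansion}
There is $\epsilon\in(0,\frac12)$, depending only on $n,p,q,K,C_0,\kappa$, with the following property. If $t$ is a height, $v\in\mathcal S(\Lambda B)$, $v\le t$, and $v=0$ on $B$, then $v\le(1-\epsilon)t$ on $2B$.
\end{lemma}

\begin{proof}
Let $\ell$ be a large integer, to be fixed in Step~3. Implicit constants do not depend on $\ell$.

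\textit{Step 1: choice of a level.} Let $Z_j$ be the essential closure of $\{v>(1-4^{-j})t\}\cap8\kappa B$. These sets decrease. Cover the closure of $8\kappa B$ by $m=m(n,\kappa,\ell)$ balls of diameter $\rho_\ell/2$. For some $j\in\{0,\dots,m\}$, the sets $Z_j$ and $Z_{j+1}$ meet the same balls of this cover. Put
\[
s=4^{-j}t,\qquad w=(v-t+s)_+,\qquad Z=Z_{j+1}.
\]
Then $w\in\mathcal S(\Lambda B)$ and $w\le s$, and $Z$ is the essential closure of $\{w>3s/4\}\cap8\kappa B$.

We will show that $w\le7s/8$ on $2B$. This proves the lemma with $\epsilon=4^{-m}/8$. We may assume $Z\ne\emptyset$, and we put $d=\dist(\cdot,Z)$. By the choice of $j$,
\begin{equation}\label{eq:gap}
w=0\qquad\text{on }8\kappa B\cap\{d>\rho_\ell/2\}.
\end{equation}

\textit{Step 2: energy at every scale.} Let $1\le k\le\ell$, let $x\in4\kappa B$ satisfy $d(x)=\rho_k$, and put $B'=B(x,4\rho_k)$. The ball $\frac12B'$ meets $Z$, so $\sup_{\frac12B'}w>3s/4$. Corollary~\ref{cor:thick} for $(w-s/2)_+$ gives
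\[
\capa_s(\{w>s/2\}\cap B',\kappa B')\gtrsim\Gamma_s(B').
\]
By \eqref{eq:gap}, $w=0$ on $\frac18B'$. So \eqref{eq:lower} gives the same lower bound for the capacity of $\{w=0\}\cap B'$. Applying \eqref{C2} to $\min\{w,s/2\}$, we obtain
\[
\Gamma_s(B')\lesssim\J(w,\kappa B').
\]

\textit{Step 3: conclusion.} By Lemma~\ref{lem:scales} and \eqref{eq:en}, there is $f\in W(4\kappa B)$ with $0\le f\le s$, $f=s$ on $Z$, $f=0$ on $\{d\ge r/2\}$, and
\[
\J(f,4\kappa B)\lesssim\ell^{1-p}\Gamma_s(4B).
\]
Since $Z$ misses $B$, we have $f=0$ on $\frac12B$. By \eqref{eq:lower}, $\capa_s(\frac12B,4\kappa B)\gtrsim\Gamma_s(4B)$.

Suppose that $\sup_{2B}w>7s/8$. Then Corollary~\ref{cor:thick} for $(w-3s/4)_+$ gives $\capa_s(Z\cap4B,4\kappa B)\gtrsim\Gamma_s(4B)$ as well. Now \eqref{C2} on $4B$ yields $1\lesssim\ell^{1-p}$. We fix $\ell$ so large that this is false.
\end{proof}

\begin{lemma}[Clustering]\label{lem:cluster}
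For $0<\eta<\frac14$ there is $\sigma\in(0,1)$, depending only on $\eta,n,p,q,K,C_0,\kappa$, with the following property. Let $t$ be a height, let $B$ have radius $r$, and let $u$ be a $K$-quasi-minimizer in $\Lambda B\Subset\Omega$ with $0\le u\le t$ and $\sup_Bu>4\eta t$. Then $u\ge\eta t/2$ on some ball of radius $\sigma r$ centered in $5B$.
\end{lemma}

\begin{proof}
Here implicit constants may depend on $\eta$, but not on the integer $\ell$. Put $s=\eta t$. Let $Z\ne\emptyset$ be the essential closure of $\{u>3s\}\cap4B$, and let $d=\dist(\cdot,Z)$. Suppose that the conclusion fails for $\sigma=2\rho_\ell/r$.

Let $B'=B(x,4\rho_k)$ with $1\le k\le\ell$ and $d(x)=\rho_k$. Then $x\in5B$, so $\inf_{\frac12B'}u<s/2$. Also $\sup_{\frac12B'}u>3s$. Apply Corollary~\ref{cor:thick} to $(s-u)_+$ and to $(u-2s)_+$. It shows that both $\{u<s\}\cap B'$ and $\{u>2s\}\cap B'$ have $\capa_s(\cdot,\kappa B')\gtrsim\Gamma_t(B')$. By \eqref{C2}, $\Gamma_t(B')\lesssim\J(u,\kappa B')$.

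The function given by Lemma~\ref{lem:scales} vanishes outside $5B$. Together with \eqref{eq:en}, it gives
\[
\capa_t(\{u>3s\}\cap4B,4\kappa B)\lesssim\ell^{1-p}\Gamma_t(4B).
\]
By Corollary~\ref{cor:thick} for $(u-3s)_+$, the left side is $\gtrsim\Gamma_t(4B)$. This is a contradiction for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \textup{(a)}$\Rightarrow$\textup{(d)}]
\textit{Harnack inequality.} Let $B_0$ have radius $r$, and let $u$ be a $K$-quasi-minimizer in $3\Lambda B_0\Subset\Omega$ with $0\le u\le T$. By Theorem~\ref{thm:bounded}, $u$ is bounded on $B_0$. Write $\epsilon=2^{-\gamma}$. Lemma~\ref{lem:expansion} for $(\inf_Bu-u)_+$ shows that
\begin{equation}\label{eq:inf}
\inf_{2B}u\ge2^{-\gamma}\inf_Bu\qquad\text{whenever }\Lambda B\subset3\Lambda B_0.
\end{equation}

Put $m(\tau)=\sup_{\tau B_0}u$ and $G=\sup_{0<\tau<1}(1-\tau)^\gamma m(\tau)$. We may assume $G>0$. Choose $\tau$ with $(1-\tau)^\gamma m(\tau)>G/2$, and put $\theta=(1-\tau)/2$ and $t=m(\tau+\theta)$. Then
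\[
m(\tau)\le t\le\theta^{-\gamma}G<2^{\gamma+1}m(\tau).
\]
Some ball $B$ of radius $\theta r/\Lambda$ centered in $\tau B_0$ has $\sup_Bu\ge m(\tau)$. On $\Lambda B$ we have $u\le t$. Lemma~\ref{lem:cluster} with $\eta=2^{-\gamma-3}$ gives a ball of radius $\sigma\theta r/\Lambda$, centered in $B_0$, on which $u\ge\eta t/2$. Double this ball until its radius lies in $[2r,4r)$. By \eqref{eq:inf},
\[
\inf_{B_0}u\ge\Big(\frac{\sigma\theta}{4\Lambda}\Big)^\gamma\frac{\eta t}2\gtrsim G\gtrsim\sup_{\frac12B_0}u.
\]
The form stated in (b) follows by joining points of $B$ with chains of boundedly many small balls.

\textit{H\"older estimate.} Let $u,B,S$ be as in (c), with $u$ a $K$-quasi-minimizer of finite oscillation. Put $\theta=1/(4\Lambda)$. It suffices to show that the oscillation drops by a fixed factor from $B$ to $\frac\theta2B$, since this can be iterated.

If $S$ misses $\theta B$, we apply the Harnack inequality to $u-\inf_{\theta B}u$ and to $\sup_{\theta B}u-u$. Adding the results gives the factor $(H-1)/(H+1)$.

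Otherwise $S$ contains a ball $B'$ of radius $\theta r$ centered in $2\theta B$. Then $\theta B\subset4B'$ and $2\Lambda B'\subset B$. We have $u_+\in\mathcal S(B)$, because every $\psi$ with $0\le\psi\le u_+$ vanishes on $S$. Put $t=\sup_Bu_+\le T$. Apply Lemma~\ref{lem:expansion} to $u_+$ on $B'$, and then to $(u_+-(1-\epsilon)t)_+$ on $2B'$. We obtain $u_+\le(1-\epsilon^2)t$ on $\theta B$. The same argument applies to $(-u)_+$. Since $\osc_Bu=\sup_Bu_++\sup_B(-u)_+$, we get the factor $1-\epsilon^2$.
\end{proof}

\subsection{Necessity}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \textup{(b)}$\Rightarrow$\textup{(a)} and \textup{(c)}$\Rightarrow$\textup{(a)}]
Let $t$ be a height.

\textit{Step 1: each of \textup{(b)} and \textup{(c)} implies \eqref{C2}.} Both statements give interior decay of the oscillation. So there is $\kappa\ge10$ such that $\osc_Bh\le t/2$ for every minimizer $h$ in $\kappa B$ with $0\le h\le t$.

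Let $f$ be admissible for $\con_t(E,F,\kappa B)$, and let $h$ be a minimizer in $f+W_0(\kappa B)$. After truncation we may assume $0\le h\le t$. Then either $h\ge t/4$ on $B$ or $h\le3t/4$ on $B$. Hence $g=\min\{4|f-h|,t\}\in W_0(\kappa B)$ equals $t$ on $E$ or on $F$. Moreover,
\[
\J(g,\kappa B)\le8^q\big(\J(f,\kappa B)+\J(h,\kappa B)\big)\le2\cdot8^q\J(f,\kappa B).
\]

\textit{Step 2: \textup{(c)} implies \eqref{C1}.} Let $B$ have radius $r$, let $2B\subset U\Subset\Omega$, and let $u$ be a potential of $B$ in $U$. Choose $\sigma\le\frac12$ with $C\sigma^\beta\le\frac12$. Apply (c) to $t-u$, with $S=\overline B$, on the balls $B(x,r)$ with $x\in\partial B$. This gives $u\ge t/2$ on $(1+\sigma)B$. Hence
\[
\capa_t((1+\sigma)B,U)\le2^q\capa_t(B,U).
\]
A bounded number of iterations gives \eqref{C1}.

\textit{Step 3: \textup{(b)} implies \eqref{C1}.} Let $4B\subset U\Subset\Omega$, and choose coordinates $x=(x_1,x')$ with $B=B(0,r)$. Consider the tube
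\[
D=\{|x_1|<3r,\ |x'|<r/2\}\subset4B.
\]
Let $h_0$ equal $t$ for $x_1\le-r/2$, vanish for $x_1\ge r/2$, and be affine in between. Let $h\in h_0+W_0(D)$ be a minimizer with $0\le h\le t$. One of $h$ and $t-h$ has supremum at least $t/2$ on $\frac18B$. The two cases differ only by the direction of the $x_1$-axis, so we assume it is $h$. A Harnack chain along the axis gives $h\ge ct$ on $B(2re_1,r/8)$, with $c=c(H)>0$.

Let $u$ be a potential of $B$ in $U$. The function $(h-h_0-u)_+\in W_0(D)$ vanishes on $B$, and $B$ contains $D\cap\{|x_1|<3r/4\}$. Therefore
\[
\psi=\one_{\{x_1>0\}}(h-h_0-u)_+\in W_0(D),
\]
and on $\{\psi>0\}$ we have $h_0=0$ and $\psi=h-u$. Minimality of $h$ gives $\J(h,\{\psi>0\})\le\J(u,\{\psi>0\})$. So $u+\psi$ is also a potential of $B$ in $U$. Replacing $u$ by it, we have $u\ge ct$ on $B(2re_1,r/8)$.

The sphere $\partial(2B)$ is connected because $n\ge2$, and $u$ is a minimizer in $U\setminus\overline B$. A second Harnack chain gives $u\ge c't$ near $\partial(2B)$, with $c'=c'(H)\in(0,1)$. The function equal to $c't$ on $2B$ and to $\min\{u,c't\}$ elsewhere shows that
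\[
\capa_{c't}(2B,U)\le\capa_t(B,U).
\]
By \eqref{eq:scale}, this is \eqref{C1}.
\end{proof}

\subsection{More general spaces}\label{sec:manifolds}

Very little Euclidean geometry was used. We record the consequence for the $p$-Laplacian on manifolds.

\begin{theorem}\label{thm:manifold}
Let $X$ be a complete, connected, non-compact Riemannian manifold in which every ball is covered by a bounded number of balls of half the radius. Let $1<p<\infty$ and $\phi(x,t)=\omega(x)t^p$ with $\omega,1/\omega\in L^\infty_{\rm loc}(X)$. The following are equivalent:
\begin{enumerate}
\item $\phi\in\mathcal C_\infty$;
\item the Harnack inequality holds for minimizers;
\item the Harnack inequality holds for $K$-quasi-minimizers, for every $K$.
\end{enumerate}
In particular, the Harnack inequality is preserved when the metric and the weight are replaced by comparable ones.
\end{theorem}

For $p=2$ the covering assumption follows from the Harnack inequality in the setting of \cite{BM18}. We do not know whether this is so for $p\ne2$.

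\begin{proof}
We take $W=W^{1,p}$ and $W_0=W_0^{1,p}$. Lemmas~\ref{lem:compact} and~\ref{lem:cap} follow from reflexivity and Friedrichs' inequality on bounded open sets. Beyond these, the proof of the Harnack inequality from $\mathcal C_\infty$ uses only the triangle inequality, bounded covers and overlaps, and chains of balls along geodesics. So it carries over, as does Step~1 of the preceding proof.

It remains to deduce \eqref{C1} from (b) without connected spheres. By homogeneity we take $t=1$. Let $B=B(x_0,r)$ and $4B\subset U$, put $d=\dist(\cdot,x_0)$, and let $u$ be the potential of $B$ in $U$. Fix $y$ with $r\le d(y)<2r$. It suffices to show that $u\gtrsim1$ near $y$.

For $3r\le R\le4r$, let $V_R$ be the component of $\{r/2<d<R\}$ that contains $y$. Cover $\{d=r/2\}$ by a bounded number $m$ of balls $B_i$ of radius $r/8$ centered on it, and put $\eta=r/(m+1)$. For some $R\le4r-\eta$, the sets $V_R$ and $V=V_{R+\eta}$ meet the same balls $B_i$. Let $V'$ be the union of $V_R$ and these balls.

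Let $h$ be the potential of $\frac18B$ in $B(x_0,R+\eta)$. It is positive in that ball by the strong minimum principle. The set $V'$ is connected and lies in $\{3r/8<d<R\}$. It is covered by boundedly many balls of radius $\eta/8$ centered in it. So (b) shows that $\tilde h=h/\sup_{V'}h$ satisfies $\tilde h\gtrsim1$ on $V'$.

Every point of $\partial V\cap\{d=r/2\}$ lies in one of the chosen balls, and near it $\tilde h\le1=u$. The rest of $\partial V$ lies in $\{d=R+\eta\}$, where $\tilde h$ has zero boundary values. Since $u$ is a supersolution in $U$ and $\tilde h$ is a solution in $V$, the comparison principle gives $u\ge\tilde h$ on $V$. Hence $u\gtrsim1$ near $y$.

Finally, minimizers for a comparable metric and weight are quasi-minimizers for the original ones. Chaining transfers the Harnack inequality to the new balls.
\end{proof}

\end{document}
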